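\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\mc}{\mathbb{C}}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\jac}{\operatorname{Jac}}

\begin{document}

\title{Embedding Stein manifolds as closed hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Stein surface embeds properly holomorphically into $\mc^3$ if and only if its canonical bundle is trivial. More generally, every $(n-2)$-connected parallelizable Stein manifold of dimension $n\geq 2$ is biholomorphic to a closed hypersurface in $\mc^{n+1}$. This includes all contractible Stein manifolds. The boundary of an embedded hypersurface is moved to infinity by exposing points of the domains that it surrounds.
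\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Stein manifold of dimension $n$. Throughout the paper $X$ is connected.

\begin{defn}
The \emph{embedding dimension} $e(X)$ is the least $N$ for which there is a proper holomorphic embedding $X\to\mc^N$.
\end{defn}

We are concerned with the problem of deciding when $e(X)\leq n+1$. A closed hypersurface has trivial normal bundle, and is therefore parallelizable \cite{Fo67}. The question is whether the converse holds. For $n=1$ this is the Forster--Bell--Narasimhan conjecture (see \cite{F18}). Our first result answers the question for $n=2$.

\begin{thm}\label{thm:surfaces}
A Stein surface admits a proper holomorphic embedding into $\mc^3$ if and only if its canonical bundle is trivial.
\end{thm}

This is the case $n=2$ of the following.

\begin{thm}\label{thm:main}
Let $X$ be a parallelizable Stein manifold of dimension $n\geq2$ with $\pi_k(X)=0$ for $1\leq k\leq n-2$. Then $X$ admits a proper holomorphic embedding into $\mc^{n+1}$.
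\end{thm}

Eliashberg and Gromov \cite{EG} and Sch\"urmann \cite{Sc} proved that $e(X)\leq[3n/2]+1$ for $n\geq2$, and this is optimal for the class of all Stein manifolds \cite{Fo70}. In codimension one, the closest published results that we know are Globevnik's embedding of certain small perturbations of the polydisc into $\mc^{n+1}$ \cite{Gl}, and the results for curves in \cite{Wo,FW}. Some consequences of our theorems are:
\begin{itemize}
\item every domain of holomorphy in $\mc^2$, and every product of two open Riemann surfaces, is biholomorphic to a closed surface in $\mc^3$;
\item a Stein surface other than $\mc^2$ has $e(X)=3$ if $c_1(X)=0$, and $e(X)=4$ otherwise;
\item a contractible Stein manifold of dimension $n\geq 2$ other than $\mc^n$ has $e(X)=n+1$.
\end{itemize}

From now on $X$ is as in Theorem \ref{thm:main} and $N=n+1$. We fix a holomorphic frame of $TX$, so the differential of a map $f:X\to\mc^N$ is an $N\times n$ matrix. Let $\mathcal M$ be the set of such matrices of rank $n$. For a matrix $\theta$ let $\nu_\theta$ be the covector $v\mapsto\det(\theta,v)$, and put $\nu_f=\nu_{df}$.

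\begin{defn}
Let $K\subset\mc^N$ be compact and polynomially convex, and let $P\subset X$ be compact and $\mathcal O(X)$-convex. Let $f$ be a holomorphic embedding of a neighborhood of $P$ with $f^{-1}(K)=P$, so that its image is a closed hypersurface $Y$ in a neighborhood of $K$. We call $(P,f)$ a \emph{$K$-embedding} if
\begin{itemize}
\item[(E1)] $df$ extends from a neighborhood of $P$ to a continuous map $X\to\mathcal M$, and
\item[(E2)] $Y=\{F=0\}$, where $F$ is holomorphic near $K$ and $dF=e^j\nu_f$ along $Y$ for a holomorphic function $j$.
\end{itemize}
Maps $f'$ \emph{approximate $f$ over} a compact set $K_0\subset K$ if, for every small neighborhood $U$ of $f^{-1}(K_0)$, they can be chosen arbitrarily close to $f$ on $U$ and with $f'^{-1}(K_0)\subset U$.
\end{defn}

Most of the work goes into the next result.

\begin{thm}\label{thm:enlarge}
Let $B$ be a closed ball containing $K$ in its interior. Every $K$-embedding can be approximated over $K$ by $B$-embeddings.
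\end{thm}

The key tool is the exposing of points, introduced for curves in \cite{Wo,FW} and developed in higher dimension by Diederich, Forn{\ae}ss and Wold \cite{DiFW} and by Deng, Forn{\ae}ss and Wold \cite{DFW}. Once a boundary point of $K$ is exposed, a global coordinate cuts off a convex cap of $K$. The size of this cap does not depend on the hypersurface, however complicated that has become. We enlarge the cap by first completing $Y$ to a singular hypersurface, and then moving the singularities and the boundary out of the way.

\section{Hulls and automorphisms}

In this section we collect the known results that will be used. We write $\|\cdot\|$ for the maximum norm and $\Delta_r$ for the disc of radius $r$.

Two compact sets are \emph{separated} if some entire function is close to $1$ on one of them and close to $0$ on the other. The hull of their union is then the union of their hulls. Two sets that lie in complementary closed parts of a holomorphically convex compact set are separated. We use the following facts about hulls in Stein manifolds (see \cite{St,F17}).
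\begin{itemize}
\item[(H1)] Hulls are upper semicontinuous. If $g$ is biholomorphic near a holomorphically convex set $E$ and $\hull g(E)$ lies in the range of $g$, then $g(E)$ is holomorphically convex.
\item[(H2)] Let $K$ be holomorphically convex, and let $E$ be a compact subset of a subvariety $V$ that is closed in a neighborhood of $\hull(K\cup E)$. Then $\hull(K\cup E)=K\cup\hull((K\cap V)\cup E)\subset K\cup V$.
\item[(H3)] (Rossi) If $H=\hull E$ and $O$ is open, then $H\cap\overline O$ lies in the hull of $(E\cap\overline O)\cup(H\cap\partial O)$.
\end{itemize}

A $K$-embedding restricts to polynomially convex subsets of $K$. By (H1) it extends to small polynomially convex neighborhoods of $K$, and the notion is stable under small perturbations. By Oka's principle, it suffices in (E2) to find a continuous $F$ with zero set $Y$ which near $Y$ has the form $e^jw$, with $j$ continuous, $w$ holomorphic, and $dw=\nu_f$ along $Y$.

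\begin{lem}[\cite{AL,FR,Ku,Va}]\label{lem:AL}
Split the coordinates as $(z',z'')$, where $z''$ has at least two components. Let $g_s$ be an isotopy of injective holomorphic maps near a compact set $E$ which starts at the identity and preserves $z'$. Assume that every $g_s(E)$ is polynomially convex. Then $g_s$ can be approximated near $E$ by an isotopy of automorphisms which starts at the identity and preserves $z'$. If $z''=(u,y)$ and the velocity fields are divisible by $y$, the automorphisms can be chosen to fix $\{y=0\}$.
\end{lem}

For the last statement one needs that the polynomial fields in $(u,y)$ divisible by $y$ are Lie combinations of complete fields divisible by $y$. Let $a$ be a monomial in $z'$, $p\geq1$ and $q\geq0$. The fields $ay^p\partial_u$, $ay^pu\partial_u$ and $au^qy\partial_y$ are complete, and
\begin{align*}
[ay^p\partial_u,u^{q+1}y\partial_y]&=(q+1)au^qy^{p+1}\partial_y-pau^{q+1}y^p\partial_u,\\
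[ay^pu\partial_u,u^{q}y\partial_y]&=qau^qy^{p+1}\partial_y-pau^{q+1}y^p\partial_u .
\end{align*}
These give the remaining monomial fields.

\begin{lem}[{\cite[Theorem 4.1]{F03}}]\label{lem:split}
Let $A,B$ be compact sets in a complex manifold such that $A,B,A\cap B,A\cup B$ have Stein neighborhood bases and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. If a holomorphic map $\gamma$ is close enough to the identity on a fixed neighborhood of $A\cap B$, then $\gamma\circ\alpha=\beta$ near $A\cap B$. Here $\alpha,\beta$ are injective holomorphic maps on fixed neighborhoods of $A,B$, and they tend to the identity with $\gamma$.
\end{lem}

The next lemma combines Gromov's h-principle for totally real immersions \cite[\S2.4.5]{Gr} with Mergelyan's theorem \cite[Theorem 3.8.1]{F17}.

\begin{lem}\label{lem:handle}
Let $A$ and $A\cup D$ be holomorphically convex compact sets in a Stein manifold $Z$, where $D$ is a totally real submanifold with $\partial D\subset A$. Let $g$ be a holomorphic immersion of a neighborhood of $A$ into a complex manifold $Z'$. Assume that $g$ extends continuously to $D$, and that $dg$ extends to an injective complex linear bundle map $\theta:TZ|_D\to TZ'$ over $g$. Then:
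\begin{itemize}
\item[(i)] $g|_D$ can be uniformly approximated by a totally real immersion equal to $g$ near $A$, which is generically an embedding if $\dim_\mr D<\dim_\mc Z'$;
\item[(ii)] the resulting map, or any small perturbation of it, can be approximated uniformly near $A$ and in $C^2(D)$ by holomorphic immersions of neighborhoods of $A\cup D$, with differentials homotopic to $\theta$ over $A\cup D$.
\end{itemize}
\end{lem}

Finally we recall some Morse theory \cite[\S\S3.11, 5.11]{F17}. In a Stein manifold $Z$ one can pass from a small neighborhood of a holomorphically convex compact set to an arbitrarily large set in finitely many steps of two kinds. In both, $\rho$ is a smooth strictly plurisubharmonic exhaustion function.
\begin{itemize}
\item A \emph{noncritical step} replaces $\{\rho\leq a\}$ by $\{\rho\leq b\}$, where $[a,b]$ contains no critical value.
\item A \emph{handle step} attaches to $\{\rho\leq a\}$ a totally real disc of dimension at most $\dim_\mc Z$, with holomorphically convex union. The next step starts from an arbitrarily small neighborhood of that union.
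\end{itemize}
It follows that $(X,X\setminus P)$ is $(n-1)$-connected if $P$ is $\mathcal O(X)$-convex, and that $\mc^N\setminus K$ is $n$-connected if $K$ is polynomially convex.

\section{Pushing the boundary when double points are allowed}

Here we move the boundary of a holomorphic map far away, without asking for injectivity. Call $A\subset X$ \emph{round} if it is the intersection of $X$ with the closed unit ball, for some proper embedding $X\subset\mc^s$ transverse to the sphere. Every $\mathcal O(X)$-convex compact set has a basis of round neighborhoods.

The first lemma uses sums of peak functions as in L{\o}w \cite{Lo}, and an induction on colors as in Donaldson \cite{Do}.

\begin{lem}\label{lem:peak}
For every round $A$ there is $c\in(0,1)$ with the following property. Let $f$ be holomorphic near $A$, and let $\Phi_q:\mc^n\to\mc^N$, $q\in A$, be a continuous family of entire maps with $\Phi_q(0)=f(q)$. Let $S\subset\partial A$ be compact, $O$ a neighborhood of $S$, $w:S\to\mc^n$ continuous, and $\epsilon>0$. Then there are maps $v$ and $f'$, holomorphic near $A$, such that
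\begin{itemize}
\item[(i)] $|v|\leq1$ on $A$, $|v|<\epsilon$ on $A\setminus O$, and $|w+v|\geq c$ on $S$;
\item[(ii)] $|f'(q)-\Phi_q(v(q))|<\epsilon$ for $q\in A$.
\end{itemize}
\end{lem}

\begin{proof}
We will choose $k$ large and then $\lambda$ much larger. Constants $C$ depend only on $A$. Use the metric $d(q,p)=|1-\langle q,p\rangle|^{1/2}$ on the sphere, and choose a maximal $\lambda^{-1/2}$-separated set of points $p\in S$. A ball of radius $\ell\lambda^{-1/2}$, $\ell\geq 1$, contains at most $C\ell^{2s}$ of them. So we can color them with $J\leq C$ colors such that points of the same color are at least $10\lambda^{-1/2}$ apart. Put
$$g_p(q)=\big(1+\lambda(1-\langle q,p\rangle)\big)^{-k}.$$
On the sphere $\max(1,\lambda d^2)\leq|g_p|^{-1/k}\leq1+\lambda d^2$.

Let $S_p$ be the part of $S$ where $|g_p|$ is the largest of these functions. On $S_p$ we have $|g_p|\geq2^{-k}$, $\lambda d(\cdot,p)^2\leq2$ and $\sum_{p'}|g_{p'}|\leq C|g_p|$. The other points of the color of $p$ contribute at most $C2^{-k}|g_p|$ to this sum.

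Dilate about $p$, by $\lambda$ in the direction $\mc p$ and by $\lambda^{1/2}$ in the orthogonal directions. In these coordinates $|\nabla\log g_{p'}|\leq Ck$ near $S_p$ for all $p'$. As $\lambda\to\infty$, the dilated $\partial A$ converges to a quadric of real dimension $2n-1$, uniformly in $p$. Hence, for fixed $\tau<1$ and large $\lambda$, the set $S_p$ is covered by $C\tau^{1-2n}$ balls of radius $\tau$.

We construct $v=\sum v_pg_p$ color by color, with $|v_p|\leq\delta_j$ for color $j$ and $\delta_1=1/2$. Let $v^*$ be the sum over the earlier colors, and put $W=(w(p)+v^*)/g_p$ on $S_p$. Near points where $|W|\leq1$ the gradient of $W$ is at most $Ck$. So the values of $W$ of norm at most $1$ are covered by $C(k/\eta)^{2n-1}$ balls of radius $\eta$ in $\mc^n$. Comparing volumes, we find $v_p$ with
$$|W+v_p|\geq\eta_j:=c_0\delta_j^{2n}k^{1-2n}\quad\text{on }S_p,$$
where $c_0>0$ is a small constant. Set $\delta_{j+1}=c_0\eta_j$.

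Since $\eta_J$ is at least a fixed negative power of $k$, we can fix $k$ with $C2^{-k}<\eta_J/4$. Then $|w(p)+v|\geq2^{-k-1}\eta_J$ on $S_p$. Also $\sum|g_p|\leq C$ on $A$, and the terms with $p$ at a fixed positive distance from $q$ have a sum that tends to $0$ as $\lambda\to\infty$. Applying this to $Cw$ and dividing by $C$ gives (i).

Write $\Phi_q(\zeta)=f(q)+\Psi_q(\zeta)\zeta$, with $\Psi_q$ a continuous family of entire matrices. Then $f'=f+\sum g_p\Psi_p(v)v_p$ satisfies (ii) for large $\lambda$.
\end{proof}

For convex $K$, results of the following type are in \cite{FRi}.

\begin{lem}\label{lem:push}
Let $K$ be polynomially convex and contained in the interior of a closed ball $B$ centered at $0$. Let $A$ be round, and let $f_s:A\to\mc^N$, $s\in[0,1]$, be a homotopy with $f_s(\partial A)\cap K=\emptyset$, $f_0(\partial A)\cap B=\emptyset$, and $f_1$ holomorphic near $A$. Let $R>0$, and let $O$ be a small neighborhood of $\partial A$ in $A$. Then, after a reparametrization of $s$, there is a homotopy $f'_s$ with $f_0'=f_0$ such that
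\begin{itemize}
\item[(i)] $f'_s$ is as close to $f_s$ as desired on $A\setminus O$;
\item[(ii)] $f_s'(O)\cap K=\emptyset$ and $f'_s(\partial A)\cap B=\emptyset$;
\item[(iii)] $f_1'=(h,y):A\to\mc^n\times\mc$ is holomorphic near $A$, and $\|h\|>R$ on $\partial A$.
\end{itemize}
\end{lem}

\begin{proof}
Since $\dim\partial A<2N-1$, the map $f_0|_{\partial A}$ is null-homotopic in $\mc^N\setminus B$. So there is a continuous family of linear isomorphisms $U_q:\mc^n\to f_0(q)^\perp$, $q\in\partial A$.

There is also a continuous family of automorphisms $\Theta_{q,s}$, close to the identity near $K$, with $\Theta_{q,0}=\mathrm{id}$ and with $\Theta_{q,s}(f_0(q))$ close to $f_s(q)$. To get it, embed $\partial A$ in some $\mr^m\subset\mc^m$, approximate $f_s(q)$ by a polynomial, and apply Lemma \ref{lem:AL} with $z'\in\mc^m$. The isotopy is the identity near $K$ and a translation near $f_0(q)$. The maps
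$$\Phi_{q,s}(\zeta)=f_s(q)+\Theta_{q,s}(f_0(q)+\lambda U_q\zeta)-\Theta_{q,s}(f_0(q))$$
avoid a fixed neighborhood of $K$. For large $\lambda$ they send $\{c\leq|\zeta|\leq1\}$ outside any given ball. Extend $\Phi_{q,s}-f_s(q)$ to $q\in A$, using a collar and a cutoff function equal to $1$ on $O$.

Apply Lemma \ref{lem:peak} to $\Phi_{q,1}$, with $S=\partial A$ and $w=0$. Follow the homotopy $\Phi_{q,0}(sv(q))$ by $\Phi_{q,s}(v(q))$, and then by the short segment to the holomorphic map given by that lemma. We obtain (i) and (ii), with a holomorphic end map $f=(h,y)$ that is as large as we like on $\partial A$.

Let $R'=2\sqrt nR/c$ and $S=\partial A\cap\{|h|\leq2R'\}$. Near $S$ the function $|y|$ exceeds the radius of $B$. Apply Lemma \ref{lem:peak} again, with $\Phi_q(\zeta)=f(q)+(R'\zeta,0)$, $w=h/R'$, and a small neighborhood of $S$. This gives (iii) and preserves (i) and (ii).
\end{proof}

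\begin{lem}\label{lem:generic}
Let $K\subset\mc^N$ and $A\subset X$ be holomorphically convex compact sets. For generic $f\in\mathcal O(X,\mc^N)$ the set $K\cup f(A)$ is polynomially convex.
\end{lem}

\begin{proof}
Let $L$ be a closed ball disjoint from $K$. Among the maps with $f(A)\cap L=\emptyset$, those with $\hull(K\cup f(A))\cap L=\emptyset$ form an open set by (H1).

This set is also dense among them. Choose a round neighborhood $A'$ of $A$ with $f(A')\cap L=\emptyset$. Then $f|_{A'}$ is null-homotopic in $\mc^N\setminus L$. By Lemma \ref{lem:push} we can approximate $f$ on $A$ by a map $f'$ such that $f'(A')$ misses $L$ and $f'(\partial A')$ lies outside a large ball. By (H2), the hull of $K\cup f'(A)$ lies in $K\cup f'(A')$.

Now apply Baire's theorem to the balls $L$ with rational center and radius.
\end{proof}

\section{Enlarging the source}

The goal of this section is the following extension theorem.

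\begin{thm}\label{thm:source}
Let $(P,f)$ be a $K$-embedding, and let $A$ be a compact $\mathcal O(X)$-convex set containing $P$ in its interior. Then $f$ can be approximated over $K$ by maps $f'$ such that $K\cup f'(A)$ is polynomially convex and $(A,f')$ is a $(K\cup f'(A))$-embedding.
\end{thm}

\begin{proof}
It suffices to find an embedding $f'$ near $A$ that approximates $f$ over $K$ and satisfies (E1). Indeed, Lemma \ref{lem:generic} then gives polynomial convexity. For (E2), normalize $j=0$ near $K$ by Cartan's extension theorem, and take a holomorphic defining function $w$ near $f'(A)$ with $dw=\nu_{f'}$. Since $F/w=1$ on $Y$, the two functions patch together continuously.

We proceed by handle steps and noncritical steps. Let $A$ now denote the current sublevel set. By Lemma \ref{lem:generic} we may assume that $E=K\cup f(A)$ is polynomially convex. A handle step follows from Lemma \ref{lem:handle} and (E1), because $\mc^N\setminus E$ is $n$-connected.

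By a partition of unity, a noncritical step is a finite sequence of bumps $A\subset A'$, chosen independently of $f$, of the following form. In a Runge coordinate patch with coordinates $\zeta=(x,\dots)$, the sets
$$Q=A\cap\{\re x\geq-2\},\qquad B=A'\cap\{\re x\geq0\}$$
are compact and convex, $A'\setminus A\subset B\cap\{\re x>1\}$, and $f(Q)\cap K=\emptyset$.

Extend $f$ to a biholomorphic map $\Psi$ of a neighborhood of $A\times\{0\}$ in $X\times\mc_w$. Let $Q_s$ be the product of the closed $s$-neighborhood of $Q$ with $\overline\Delta_s$. Fix a small $s$; then $\Psi(Q_s)$ is polynomially convex by (H1). Choose in turn a polynomially convex neighborhood $E_1$ of $E$, a number $\delta>0$, and a compact neighborhood $E_2\subset E_1$ of $E$, such that within $Q_s\cap\{\re x\geq-3/2\}$ we have
$$\Psi^{-1}(E_2)\subset Q_{\delta/3}\subset Q_{5\delta}\subset\Psi^{-1}(E_1)\subset Q_{s/2}.$$

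Since $Q_s$ is convex, there is an automorphism $\Theta$ with $\Theta\circ\Psi$ arbitrarily close to the identity on $Q_s$ \cite{AL}. The set $\Theta(E_1)\cap\{\re x\geq-1\}$ is polynomially convex and misses $\partial Q_{3s/4}$. Its part $Z$ outside $Q_{3s/4}$ is therefore separated from $Q_{4\delta}\cap\{\re x\geq-1\}$. Moreover $\Theta(E_2)\cap\{\re x\geq-1\}\subset Q_{\delta/2}\cup Z$.

Put $\sigma(\zeta,w)=(\zeta,w+2\delta e^{-k(x+1/2)})$, and set
$$Q'=Q_\delta\cap\{\re x\geq-1/2\},\qquad Z'=\sigma(Z)\cap\{|w|\leq\delta\}.$$
For large $k$ we have $\sigma\Theta(E_2)\cap\{|w|\leq\delta\}\subset Q'\cup Z'$. Since $\sigma^{-1}(Q')\subset Q_{3\delta}$, the sets $Q'$ and $Z'$ are separated.

Keep $Q'$ fixed, and on $Z'$ dilate $\zeta$ about an interior point of the first factor of $Q'$. At each time the union is an affine image of the union of $Z'$ and a convex subset of $Q'$, so it is polynomially convex. Lemma \ref{lem:AL} gives an automorphism $\Gamma$ that preserves $w$, is close to the identity on $Q'$, and moves $Z'$ far away.

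Let $\Phi=\Gamma\sigma\Theta$ and $U=Q_{\delta/2}\cap\{\re x\geq-1/4\}$. Then $\gamma=\Phi\circ\Psi$ is arbitrarily close to the identity on $U$. Every point of $E_2$ that $\Phi$ maps into a fixed small neighborhood of $B\times\{0\}$ lies in $\Psi(U)$. Take $\alpha,\beta$ from Lemma \ref{lem:split}, and define the immersion
$$f'=\Psi\circ\alpha\ \text{ near }A,\qquad f'=\Phi^{-1}\circ\beta\ \text{ near }B.$$
It is injective on $A$ and on $B$, and $f'(A)\subset E_2$.

Suppose that $b\in B\setminus A$ and $f'(b)\in E_2$. Then $f'(b)=\Psi(e)$ with $e\in U$ close to $b$, so $f'(b)\notin K$. If also $f'(b)=f'(a)$ with $a\in A$, then $a$ is close to $b$, hence $a\in B$, which is impossible. So $f'$ embeds $A'$ with no new intersections with $K$. Condition (E1) persists since $A$ is a deformation retract of $A'$.
\end{proof}

\section{Attaching handles in the target}

In this section we carry out the handle steps in the proof of Theorem \ref{thm:enlarge}.

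\begin{thm}\label{thm:handle}
If $K\cup D$ is obtained from $K\subset\mc^N$ by a handle step, then every $K$-embedding can be approximated over $K$ by $(K\cup D)$-embeddings.
\end{thm}

After a small perturbation of a $K$-embedding $(P,f)$, we may assume that $F$ is a polynomial whose zero set $\widetilde Y$ is smooth and transverse to finitely many given submanifolds. Let $\theta:X\to\mathcal M$ be given by (E1). The connectivity of $X$ is used only in the next lemma.

\begin{lem}\label{lem:formal}
Let $K$ be a regular sublevel set transverse to $\widetilde Y$, and let $\Gamma\subset\widetilde Y$ be a compact polyhedron of dimension at most $n-1$ attached to $\widetilde Y\cap K$. Then $f^{-1}$ extends to a continuous map $g:\Gamma\to X$ with $g(\Gamma\setminus K)\cap P=\emptyset$. Moreover, $\theta\circ g$ is homotopic relative to $K$ to a map $\theta':\Gamma\to\mathcal M$ with $dF=e^j\nu_{\theta'}$, where $j$ is extended continuously. In particular $\theta'$ identifies $g^*TX$ with $T\widetilde Y|_\Gamma$.
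\end{lem}

\begin{proof}
The map extends because $X$ is $(n-2)$-connected. It can be pushed off $P$ because $(X,X\setminus P)$ is $(n-1)$-connected. The maps $\nu_{\theta\circ g}$ and $e^{-j}dF$ into $\mc^N\setminus\{0\}$ are homotopic relative to $K$ for dimensional reasons. The homotopy lifts, since $\theta\mapsto\nu_\theta$ is a fiber bundle.
\end{proof}

In $\mc^n$ the following statements are due to L{\o}w and Wold \cite{LW}.

\begin{lem}\label{lem:real}
Let $M\subset X$ be a compact totally real submanifold with $\dim M<n$. Let $P\supset\partial M$ be compact, and let $U\Subset X$ be an open neighborhood of $P$.
\begin{itemize}
\item[(i)] If $E\subset P\cup M$ is compact and $\hull E\subset U\cup M$, then $\hull\sigma(E)\subset\sigma(U\cup M)$ for all diffeomorphisms $\sigma$ that are $C^2$-close to the identity.
\item[(ii)] Assume that $P\cup M_0$ is $\mathcal O(X)$-convex for a compact neighborhood $M_0$ of $M\cap\overline U$ in $M$. Then $\hull\sigma(P\cup M)\subset\sigma(U\cup M)$ for some $\sigma$ that is arbitrarily $C^\infty$-close to the identity and supported off $\overline U$.
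\end{itemize}
\end{lem}

\begin{proof}
(i) Choose an open set $U_0\Subset U$ containing $P$ with $\hull E\subset U_0\cup M$. Let $\chi\geq0$ be supported in $U$ and equal to $1$ near $\overline U_0$. For small $\epsilon$, the function $\phi=\operatorname{dist}(\cdot,M)^2-\epsilon\chi$ is strictly plurisubharmonic on $T\setminus U_0$, where $T$ is a thin tube around $M$. It is negative on $T$ near $\overline U_0$. Extend $\max(\phi,0)$ by $0$ to $U_0$. Its composition with $\sigma^{-1}$ is plurisubharmonic on $\sigma(U_0\cup T)$, which contains $\hull\sigma(E)$ by (H1). This function vanishes on $\sigma(E)$, hence on the hull.

(ii) Cover $\overline{M\setminus M_0}$ by small closed discs $D_1,\dots,D_m\subset M\setminus\overline U$, and put $E_i=P\cup M_0\cup D_1\cup\dots\cup D_i$. Consider the Baire space of diffeomorphisms close to the identity and supported in a fixed compact neighborhood of the discs that misses $\overline U$. Each $\sigma(D_i)$ is $\mathcal O(X)$-convex. By (i), it suffices to show that for generic $\sigma$
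$$\hull\sigma(E_i)=\hull\sigma(E_{i-1})\cup\sigma(D_i).$$

Let $L$ belong to a countable basis of closed balls. Consider the open set of $\sigma$ for which $L$ misses $\hull\sigma(E_{i-1})$ and is separated from $\sigma(D_i)$. We must show that the open condition $L\cap\hull\sigma(E_i)=\emptyset$ is dense there.

Make $\sigma(D_i)$ real analytic. It then lies in a smooth local hypersurface $\{a=0\}$. Approximate $a$ near $\sigma(D_i)$, and $1$ on $L$, by a function $a'\in\mathcal O(X)$, and move the disc slightly into $\{a'=0\}$. By (H1) and (H2), the hull now misses $L$.
\end{proof}

\emph{Proof of Theorem \ref{thm:handle}:}
Take $\widetilde Y$ transverse to $\partial K$, $D$ and $\partial D$. Then $\Gamma=\widetilde Y\cap D$ is totally real, of dimension at most $N-2=n-1$. By Lemmas \ref{lem:formal} and \ref{lem:handle}(i), $f^{-1}$ extends to a totally real embedding $g$ of $\Gamma$ with $g(\Gamma\setminus K)\cap P=\emptyset$.

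For a small polynomially convex neighborhood $K_1$ of $K$, the image of $\widetilde Y\cap(K\cup D)\cap K_1$ is $\mathcal O(X)$-convex by (H1). So Lemma \ref{lem:real}(ii) applies to $M=g(\Gamma)$ and a small $U$. Perturb $g$ accordingly, and approximate it by a holomorphic embedding $g'$ using Lemma \ref{lem:handle}(ii).

By Lemma \ref{lem:real}(i) and (H1), the set $P'=g'(\widetilde Y\cap(K\cup D))$ is $\mathcal O(X)$-convex. Put $f'=g'^{-1}$. Then $df'\circ g'$ is homotopic to $\theta'$, which gives (E2), and to $\theta\circ g'$, which gives (E1).
\hfill$\square$

\section{The model case of a convex cap}

Write the coordinates of $\mc^N$ as $(t,u,y)\in\mc^{n-1}\times\mc\times\mc$. Put $z=(t,u)$, $x=t_1$ and $\pi(t,u,y)=(t,0,0)$. This section is devoted to the central step.

\begin{thm}\label{thm:cap}
Let $K,K'$ be polynomially convex, let $Q\subset K$ be compact and convex, and let $\tau>0$. Put $K^\flat=K'\cap\{\re x\leq3\tau\}$, and assume that
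\begin{itemize}
\item[(a)] $K^\flat\subset K$ and $K^\flat\cap\{\re x\geq0\}\subset Q$;
\item[(b)] $\pi(Q)\subset Q$ and $\pi(K'\cap\{\re x\geq0\})\subset Q$.
\end{itemize}
Then every $K$-embedding can be approximated by $K'$-embeddings over any compact subset of the interior of $K^\flat$.
\end{thm}

Suppose that $A$ is round, $f_1=(h,y)$ is holomorphic near $A$, and $\|h\|>R$ on $\partial A$. Then $h$ is finite over $\Delta_R^n$, and the image of $f_1$ in $\Delta_R^n\times\mc$ is a closed hypersurface $V$. Put
\begin{equation}\label{eq:G}
G(z,y)=\prod_{h(p)=z}(y-y(p)),\qquad
\delta(z,y)=\sum_{h(p)=z}\frac{G(z,y)}{(y-y(p))\jac h(p)}.
\end{equation}
The function $\delta$ is holomorphic, since traces of holomorphic $n$-forms under finite maps are holomorphic. Along $f_1$ we have $dG=\delta\,\nu_{f_1}$, as one sees by evaluating on $\partial_y$ at a generic point. In particular, $f_1$ is injective on the set where it is an immersion and $\delta\circ f_1\neq0$.

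\begin{lem}\label{lem:model}
Let $(P,f)$ be a $K$-embedding. For every large $R$ there is a map $f_1$ as above which approximates $f$ over $K$, and for which $\delta\circ f_1$ has a holomorphic logarithm near $P$.
\end{lem}

\begin{proof}
Enlarge $K$ slightly to a regular sublevel set, and let $B$ be a large closed ball. Since $B$ arises from $K$ by attaching handles of index at most $N$, there is a polyhedron $\Sigma$ of dimension at most $N$ such that $B$ can be isotoped, relative to $K$, into any neighborhood of $K\cup\Sigma$. Take $\widetilde Y$ transverse to $\partial K$ and $\Sigma$, and apply Lemma \ref{lem:formal} to $\Gamma=\widetilde Y\cap\Sigma$.

By the Smale--Hirsch theorem and general position, $f^{-1}$ extends to an orientation preserving smooth embedding $g$ of a neighborhood of $\widetilde Y\cap(K\cup\Sigma)$ in $\widetilde Y$ into $X$. Choose a diffeomorphism $\phi$ of $\mc^N$, isotopic to the identity relative to $K$, such that $\phi(B)\cap\widetilde Y$ is a smooth domain in that neighborhood. Define $f_0=\phi^{-1}\circ g^{-1}$ on $g(\phi(B)\cap\widetilde Y)$. Since $S^{2N-1}$ is $2n$-connected, $f_0$ extends continuously to $X$, with the remaining points mapped outside $B$.

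Choose a large round $A$, and extend $f$ approximately to $A$ by Theorem \ref{thm:source}. The set $A$ arises from $P$ by attaching handles of index at most $n$, and $\mc^N\setminus K$ is $n$-connected. So this extension is homotopic to $f_0$, by a homotopy that is small near $P$ and avoids $K$ elsewhere. Let $f_1$ be the end map given by Lemma \ref{lem:push}, and let $F_1$, close to $F$, be a function as in (E2) for $f_1$.

Choose finitely many loops that generate $H_1(K)$ and miss $\widetilde Y$. The winding number of $G$ along such a loop is the intersection number of $f_1$ with a spanning disc in $B$. By Lemma \ref{lem:push}(i),(ii), it equals that of $f_0$, which is the winding number of $F$. Hence $G/F_1$ has a logarithm near $K$, and the claim follows from (E2).
\end{proof}

The singular locus of $V$ has codimension at least two, and we avoid it by means of automorphisms, as in \cite{F03}. To keep (E1) and (E2) we must avoid a somewhat larger set.

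\emph{Proof of Theorem \ref{thm:cap}:}
Enlarge $K$ slightly, so that it contains $K^\flat\cup Q$ in its interior. After a dilation, $K\cup K'\subset\Delta_1^N$. Take $f_1$ from Lemma \ref{lem:model} with $R\geq10$, and let $|y|\leq M$ on $A$.

\emph{Step 1: the set to be avoided.}
Multiply $G$ and $\delta$ by the exponential of a suitable polynomial, so that $\delta\circ f_1$ is close to $1$ near $P$.

By (E1) and the Oka--Grauert principle, there is a holomorphic map $\Theta:X\to SL_N(\mc)$ whose first $n$ columns are close to $df_1$ near $P$. Let $\mu$ be the product of the $n$ leading principal minors of $\Theta^{-1}df_1$. It is close to $1$ near $P$. We claim that
\begin{equation}\label{eq:E1}
\text{on $\{\mu\neq0\}$, $df_1$ is homotopic in $\mathcal M$ to the first $n$ columns of $\Theta$.}
\end{equation}
Indeed, the $LDU$ decomposition of the upper block deforms $\Theta^{-1}df_1$ to a matrix with columns $d_ie_i$, where $d_i\neq0$. Each column in turn can be moved linearly to $e_N$ and then to $e_i$.

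After small perturbations, $\delta\circ f_1$ and $\mu$ are nonconstant on every component of $h^{-1}(\Delta_{10}^n)$. Put
$$E_0=f_1\big(\{\delta\circ f_1\in(-\infty,0]\}\cup\{\mu=0\}\big)\cap\{\|z\|\leq9\}.$$
The first part of this set is separated from $K\cap V$ by a function of $\delta$. The second part lies in a subvariety that misses $K$. By (H2), there is a polynomial $a$ that is close to $1$ on $K$ and close to $0$ on $E_0$.

Let $W$ be the image under $h$ of the zero set of $(\delta\circ f_1)\mu\jac h$. After a slight dilation, $h(E_0)$ and $W$ meet $\{|u|=4\}$ in subanalytic sets of real codimension at least $1$ and $2$, respectively.

\emph{Step 2: making the boundary thin.}
We use high powers as in Bishop \cite{Bi}, arranged to form a shift-like automorphism (compare \cite{Gl}). Fix a small $\epsilon$ with $0<\epsilon(M+10)<1$. For a large integer $m$ and $b\in\mc^{n-1}$ with $2\leq|b_j|\leq3$, put $t_n=y$ and
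$$t_j'=t_j+(t_j/2)^m-(b_ju/4)^m+\epsilon t_{j+1}\quad(j<n),\qquad y'=t_1-10 .$$
Then $(t',u,y')$ are global coordinates, since $t_1,\dots,t_n$ can be recovered in turn.

If $|y|\leq M$, $|u|\leq5$ and $\|t'\|\leq2$, then $\|t\|<8$, by downward induction on $j$. So $V$ is closed in the cylinder $\{\|t'\|\leq2,\ |u|\leq5\}$, and there $|y'+10|<8$ on $V$. If moreover $|u|=4$, then $|(2t_j/(b_ju))^m-1|\leq11\cdot2^{-m}$. Hence the point $(t,u)$ lies in one of the $m^{n-1}$ disjoint tubes
$$\{|t_j-\zeta_jb_ju/2|<C2^{-m},\ j<n\},\qquad\zeta_j^m=1.$$

Let $I_0$ be the set of $u\in\partial\Delta_4$ over which a closed tube meets $h(E_0)$. The $s$-neighborhood of a compact subanalytic set of positive codimension has volume $O(s)$. So the mean over $b$ of the length of $I_0$ is $O(m^{n-1}2^{-m})$. The same bound holds for the measure of the set of $b$ for which a closed tube meets $W$ over $\partial\Delta_4$. For large $m$ we can therefore choose $b$ such that the tubes miss $W$ over $\partial\Delta_4$, and $I_0$ has arbitrarily small length.

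Cover $I_0$ by a nonempty finite union $I$ of disjoint closed arcs of small total length. Let $\varrho>4$ be so close to $4$ that over $\{4\leq|u|\leq\varrho\}$ the tubes still miss $W$ and contain the projection of $V\cap\{\|t'\|\leq2\}$. Join each arc of $I$ by a radial segment to a point $u_i\in\partial\Delta_\varrho$. Let $I'$ be the union of $I$ and these segments. Put
\begin{align*}
Z&=\{y'=0\}\cup\bigcup\nolimits_i\{u=u_i\},\\
E^*&=\Big((E_0\cap\{|u|\leq4\})\cup(V\cap\{u\in I'\})\cup Z\Big)\cap\{\|t'\|\leq1,\ |u|\leq\varrho,\ |y'|\leq21\}.
\end{align*}

The set $E^*$ is separated from $K$. Indeed, $a$ is bounded on $f_1(A)$ independently of $m$. As $I$ is short, there is an outer function $\chi$ on a slightly larger disc, with $|\chi|\leq1$, which is close to $1$ on $\overline\Delta_1$ and as small as needed on $I'$. Then $a\chi(u)$ separates $K$ from the first two parts of $E^*$, and (H2) takes care of $Z$.

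The map $\iota=(t',u,y)$ is arbitrarily close to the identity on $\Delta^N_{5/4}$. Replace $K',K^\flat,Q$ by their preimages under $\iota$; we compose with $\iota$ at the end. Then still $K^\flat\cup Q\subset K$. Put $x'=t_1'$ and $\kappa_s=\iota^{-1}\circ(t,su,sy)\circ\iota$. These maps preserve $t'$, and $\kappa_s(Q)\subset Q$ for $s\in[0,1]$ by (b).

\emph{Step 3: moving $K'$ off $E^*$.}
Let $E$ be the hull of $E^*\cap\{\re x'\geq2\tau\}$. It lies in $V\cup Z$ and is separated from $K$. By (b) we can fix $s_0>0$ so small that $\kappa_{s_0}(K')\cap E=\emptyset$.

For a function $\phi$ holomorphic on $\{\re x'>\tau\}$, put $\sigma(t',u,y')=(t',u,y'e^{\phi(x')})$. We claim that for generic small $\phi$ the sets
$$\kappa_s(K^\flat)\cup\sigma(E),\qquad s_0\leq s\leq1,$$
are all polynomially convex. Let $H_s$ denote their hulls.

Take a closed ball $\mathcal B\subset\{\re x'<\tau\}\setminus Z$, and a closed interval of values $s$ for which $\mathcal B$ misses $\kappa_s(K^\flat)$. The condition that $\mathcal B$ misses $H_s$ for all these $s$ is open in $\phi$. It is also dense. Indeed, by Runge's theorem we may take $\phi$ entire and with $\re\phi$ very large on $x'(\mathcal B)$. Since $|y'|>2$ on $V$, the hypersurface $\sigma(V)\cup Z$ in the cylinder of Step 2 then misses $\mathcal B$, and (H2) applies.

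By Baire's theorem, for generic $\phi$ and all $s$,
$$H_s\cap\{\re x'\leq0\}\subset\kappa_s(K^\flat)\cup Z .$$
For small $\phi$ the set $Q\cup\sigma(E)$ is polynomially convex. So (a), (H3) and (H2) give $H_s\cap\{\re x'\geq0\}\subset Q\cup\sigma(E)\cup Z$. Thus $H_s$ lies in the disjoint union of $\kappa_s(K^\flat)\cup Q$ and $\sigma(E)\cup Z$. This proves the claim.

Now apply Lemma \ref{lem:AL} to the following isotopy of $K^\flat\cup E$. First deform $E$ to $\sigma(E)$ by scaling $\phi$, and then apply $\kappa_s$ to $K^\flat$. The velocity fields are divisible by $y'$. We obtain an automorphism $\Gamma$ that preserves $t'$, fixes $\{y'=0\}$, and is close to $\kappa_{s_0}$ near $K^\flat$ and to $\sigma$ near $E$. Put
$$\psi=\Gamma^{-1}\circ\kappa_{s_0},\qquad L=\psi(K').$$
Then $\psi$ is close to the identity on $K^\flat$. The set $L$ is polynomially convex, lies in $\{\|t'\|<1\}$, and misses $E\cup\{y'=0\}$. Its part in $\{\re x'\leq2\tau\}$ lies in $K$. Hence $L\cap E^*=\emptyset$.

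\emph{Step 4: moving the boundary off $L$.}
This is a variant of Wold's argument \cite{Wo}. Choose $R_1$ with $L\subset\{|u|<R_1,\ |y'|>1/R_1\}$, and pick one point in each arc of $\partial\Delta_\varrho\setminus\{u_i\}$. Expose these points (\cite{FW}, or \cite[Theorem 1.1]{DFW} in $\mc$). This gives a univalent function $\varphi$ near $\overline\Delta_\varrho$, close to the identity outside small neighborhoods of these points, with $|\varphi|>R_1$ on small open arcs around them.

Let $T$ be the rest of the circle. The set $\overline\Delta_4\cup I'\cup T$ has connected complement. By Mergelyan's theorem there is a polynomial $g$ that is close to $0$ on $\overline\Delta_4\cup I'$, has $|e^g|<21/20$ on $T$, and has $20|e^g|<1/R_1$ on $T$ outside tiny neighborhoods of the $u_i$. The map
$$S(t',u,y')=(t',\varphi(u),y'e^{g(u)})$$
is injective on $\Omega=\{\|t'\|\leq2,\ |u|\leq\varrho\}$. With good enough approximations,
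\begin{equation}\label{eq:avoid}
S(V\cap E^*)\cap L=\emptyset,\qquad S\big(\Omega\cap\{|u|=\varrho,\ |y'|\leq20\}\big)\cap L=\emptyset .
\end{equation}
For the second statement, note that an image point with $\|t'\|\leq1$ has $|u|>R_1$, or has $|y'|<1/R_1$, or is close to $E^*\cap\{u=u_i\}$ for some $i$.

\emph{Step 5: the new embedding.}
Put
$$P'=\{p\in A: f_1(p)\in\Omega,\ Sf_1(p)\in L\},\qquad f'=\psi^{-1}\circ S\circ f_1.$$
The set $P'$ is $\mathcal O(X)$-convex, and by \eqref{eq:avoid} it lies in $\{|u|<\varrho\}$. On $P'$ we have $\mu\neq0$ and $\delta\circ f_1\neq0$. This follows from \eqref{eq:avoid} where $|u|\leq4$, and from the choice of $\varrho$ elsewhere. So $f'$ is an embedding near $P'$ with $f'^{-1}(K')=P'$, and it approximates $f$ as required.

The maps $S$, $\psi$ and $\iota$ are defined on contractible sets, so they affect neither (E1) nor the logarithm in (E2). Thus (E1) follows from \eqref{eq:E1}.

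For (E2), we first show that $\delta\circ f_1$ has a logarithm on $P'$. Where $|u|\leq4$ we use the principal branch. The radial segments cut $\{4\leq|u|\leq\varrho\}$ into sectors. Over a sector each tube is contractible, $h$ is unbranched, and $\delta\circ f_1\neq0$. By \eqref{eq:avoid}, $P'$ misses the radial segments, and it can enter a sector only across its one arc of $\partial\Delta_4\setminus I$. The part of a tube over that arc is connected and misses $h(E_0)$. So the principal branch extends to each sheet.

It remains to find a defining function near $L$. Extend the product in \eqref{eq:G} continuously from $\{\|z\|\leq9\}$ to all $z$, keeping its roots in $\overline\Delta_M$. By Step 2, the zero set of $G$ in $\Omega$ is then $V\cap\Omega$. The set $\Omega\cap\{|y'|\geq19\}$ has the homotopy type of a circle, so $G/y'^d$ has a logarithm there for some integer $d$. Cutting off this logarithm, we get a continuous function $G_1$ on $\Omega\setminus\{y'=0\}$ with the same zeros, equal to $G/y'^d$ near $V$ and to $1$ for $|y'|\geq20$.

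By \eqref{eq:avoid}, $G_1\circ S^{-1}$ extends by $1$ to a continuous function near $L$. Both $\delta$ and $y'$ have logarithms on $f_1(P')$. So the pullback of this function by $\psi$ verifies (E2).
\hfill$\square$

\section{Exposing points and passing noncritical levels}

We now prove the theorems stated in the introduction. Condition (b) of Theorem \ref{thm:cap} need not hold for a general convex cap. At scale $r$ it holds up to an error $O(r^3)$, whereas we will gain a multiple of $r^2$.

\begin{lem}\label{lem:noncritical}
Let $\rho$ be a smooth strictly plurisubharmonic exhaustion function on $\mc^N$ without critical values in $[a,b]$, and let $a'<a$. Every $\{\rho\leq a\}$-embedding can be approximated over $\{\rho\leq a'\}$ by $\{\rho\leq b\}$-embeddings.
\end{lem}

\begin{proof}
We show that there is $\epsilon>0$ such that, for small $r$ and all $c\in[a,b]$, we can pass from $\{\rho\leq c\}$ to $\{\rho\leq c+\epsilon r^2\}$ with approximation over $\{\rho\leq c-5r^2\}$. Finitely many such steps prove the lemma. All constants below are independent of $c$ and $r$.

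Let $\rho(p)=c$. By \cite[Theorem 1.1]{DFW}, there is an automorphism of $\mc^N$ that maps $\{\rho\leq c\}$ into a closed ball, with only $p$ going to its boundary. For all nearby points $p'$, the same automorphism maps $\{\rho\leq\rho(p')\}$ into a ball of twice the radius that is tangent at the image of $p'$. So finitely many automorphisms serve all points of $\{a\leq\rho\leq b\}$.

Composing with affine maps, we get global coordinates $(x,z_2,\dots,z_N)$ centered at $p$ with the following properties. Put $\xi=(\im x,z_2,\dots,z_N)$. The set $\{\rho\leq c+r^2,\ \re x\geq-4r^2\}$ lies in the box $\{|\xi|\leq Cr,\ |\re x|\leq Cr^2\}$, and on this box
\begin{equation}\label{eq:rho}
\rho=c+\re x+q(\xi)+O(r^3),\qquad q=q_1(\im x)+q_2(z_2)+\dots+q_N(z_N).
\end{equation}
Here the $q_i$ are uniformly positive definite real quadratic forms. To obtain this splitting, add multiples of $x$ to the $z_i$ to remove the terms that mix them with $\im x$. Then diagonalize the Hermitian and the symmetric part simultaneously. We take $C$ so large that $q\leq5r^2$ implies $|\xi|\leq Cr$.

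Fix a small $\delta>0$. Choose a maximal $\delta r$-separated set $\{p_i\}$ in $\{\rho=c\}$, and let $B_i(\lambda)$ be the ball of radius $\lambda\delta r$ about $p_i$. The balls $B_i(2)$ cover $\{|\rho-c|\leq r^2\}$.

To $p_i$ we assign the coordinates at a point $p\in\{\rho=c\}$ obtained by moving $p_i$ a small fixed multiple of $r$ in a complex tangential direction. We name them $(t,u,y)$, with $t_1=x$ and with $y$ the largest of the $z_k$ at $p_i$. If $\delta$ is small enough, then for a constant $c_1>0$
\begin{equation}\label{eq:ball}
q\leq r^2\quad\text{and}\quad q-q\circ\pi\geq c_1r^2\qquad\text{on }B_i(3).
\end{equation}

Let $\chi_i$ be a cutoff function at scale $r$ that equals $1$ on $B_i(3)$ and on the box assigned to $p_i$. Color the $p_i$ with a bounded number $J$ of colors, so that the $\chi_i$ of one color have disjoint supports. Put $\lambda_j=3-j/J$. Let $\theta_j$ be a cutoff function at scale $r$ that equals $1$ on the balls $B_i(\lambda_j)$ of colors at most $j$, and is supported in the corresponding balls $B_i(\lambda_j+1/(2J))$. Set
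$$\gamma_0=0,\qquad\gamma_j=\epsilon_j\theta_j-j\sqrt r,\qquad K_\gamma=\{\rho\leq c+r^2\gamma\},$$
with constants $1\gg\epsilon_1\gg\dots\gg\epsilon_J>0$. Since $K_{\gamma_J}\supset\{\rho\leq c+\epsilon_Jr^2/2\}$, it suffices to pass from $K_{\gamma_{j-1}}$ to $K_{\gamma_j}$.

Start with $\gamma=\gamma_{j-1}$. For each $p_i$ of color $j$ in turn, replace $\gamma$ by
$$\gamma'=\gamma+\chi_i(\gamma_j-\gamma_{j-1}).$$
Outside the balls $B_i(3)$ of color $j$ we have $\gamma_j\leq\gamma_{j-1}$, so the last of these functions is at least $\gamma_j$. All the functions $\rho-r^2\gamma$ are strictly plurisubharmonic, so the sets $K_\gamma$ are polynomially convex. We check that Theorem \ref{thm:cap} applies to $K=K_\gamma$ and $K'=K_{\gamma'}$, with $x+4r^2$ in place of $x$ and $3\tau=r^2$.

Choose a cutoff function $\beta(\xi)$ at scale $r$ with three properties on the box. It equals $1$ on the balls $B_l(\lambda_j+1/(2J))$ of colors less than $j$. It vanishes wherever $\theta_{j-1}\neq1$. It is independent of $(u,y)$ when $|(u,y)|$ is less than a small multiple of $r$. (For $j=1$ take $\beta=0$.) This is possible because of the gap between the radii, and because the box has thickness $O(r^2)$ in $\re x$. Put
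$$Q=\big\{-4r^2\leq\re x\leq-q(\xi)+r^2\big(2\epsilon_j\beta(\xi)-(j-\tfrac12)\sqrt r\big)\big\}.$$
For small $\epsilon_j$ the function $q-2\epsilon_jr^2\beta$ is convex, and on each fiber of $\pi$ it is minimal at $u=y=0$. So $Q$ is convex and $\pi(Q)\subset Q$.

On the box we have $\gamma=\gamma_{j-1}$ and $\gamma'=\gamma_j$. Since $r^3\ll r^{5/2}$, formula \eqref{eq:rho} gives $Q\subset K$ and
$$\big(K'\cap\{\re x\geq-4r^2\}\big)\setminus B_i(3)\subset Q.$$
Outside $B_i(3)$ we also have $K'\subset K$.

Finally consider a point of $K'\cap B_i(3)$, and use \eqref{eq:ball}. The point lies in $K$ if $\re x\leq-4r^2$, and in $Q$ if $-4r^2\leq\re x\leq-3r^2$. Its image under $\pi$ lies in $Q$ if $\re x\geq-4r^2$, because $\epsilon_j<c_1$. So (a) and (b) hold. By \eqref{eq:rho}, the interior of $K^\flat$ contains $\{\rho\leq c-5r^2\}$.
\end{proof}

\emph{Proof of Theorem \ref{thm:enlarge}:}
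Pass from a small neighborhood of $K$ to a set containing $B$ by handle steps and noncritical steps, using Theorem \ref{thm:handle} and Lemma \ref{lem:noncritical}. Then restrict to $B$.
\hfill$\square$

\emph{Proof of Theorem \ref{thm:main}:}
Let $X_1\subset X_2\subset\cdots$ be compact sets that exhaust $X$. We construct closed balls $B_k$, centered at $0$ and of radius at least $k$, and $B_k$-embeddings $(P_k,f_k)$. Start with $B_0=P_0=\emptyset$, for which (E1) holds because $X$ is parallelizable.

Given $(P_k,f_k)$, apply Theorem \ref{thm:source} with a set $A$ that contains $P_k\cup X_{k+1}$ in its interior. Then apply Theorem \ref{thm:enlarge} to the resulting $(B_k\cup f'(A))$-embedding and a large ball $B_{k+1}$. We obtain $P_{k+1}\supset A$ and an embedding $f_{k+1}$ that is arbitrarily close to $f_k$ near $P_k$, with $|f_{k+1}|\geq k-1$ on $P_{k+1}\setminus P_k$.

If the approximations are good enough, the $f_k$ converge to an injective holomorphic immersion $f:X\to\mc^{n+1}$ with $|f|\geq k-2$ on $P_{k+1}\setminus P_k$. So $f$ is proper.
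\hfill$\square$

\emph{Proof of Theorem \ref{thm:surfaces}:}
A closed surface in $\mc^3$ has trivial canonical bundle by adjunction. Conversely, a Stein surface has the homotopy type of a $2$-complex, so $c_1(X)=0$ implies that $TX$ is topologically trivial. It is then holomorphically trivial by the Oka--Grauert principle. Theorem \ref{thm:main} applies, since its connectivity assumption is empty for $n=2$.
\hfill$\square$

The proof does not cover $n=1$, because Theorem \ref{thm:source} uses automorphisms of $n$-dimensional fibers. It also leaves the following open.

\begin{que}
Does Theorem \ref{thm:main} hold for $n\geq3$ without the connectivity assumption?
\end{que}

\end{document}
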